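\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ii}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\pp}{\mathbf p}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Ran}{\operatorname{Ran}}

\title{Transparent Impurities and Almost Ballistic Transport in a Two-Dimensional Bernoulli--Anderson Model}
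\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a two-dimensional continuum Anderson Hamiltonian without magnetic field need not be dynamically localized. Given $\varepsilon>0$ and finitely many positive energies, we construct a smooth, compactly supported, attractive single-site potential whose Bernoulli--Anderson Hamiltonian has an extended state at each of these energies. For every configuration and every $p>0$, the $p$th moment of the position of a fixed initial state is at least $ct^{p-\varepsilon}$ at all large times. The bound persists after projection onto any neighborhood of a prescribed energy. The same operator is localized at the bottom of its spectrum. The single-site potential scatters neither a given plane wave nor its derivatives in the wave vector up to a given order. We obtain it by tuning a thin high-contrast ring, in which a radial mode is degenerate with finitely many rapidly oscillating modes, and by removing the remaining scattered field with an exact gluing. The transport bound also holds for a random displacement model with an arbitrary law of small displacements.
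\end{abstract}

\noindent\textbf{Keywords.} Bernoulli--Anderson model, dynamical delocalization, critical energy, non-scattering potential, high-contrast resonator, gluing.

\smallskip\noindent\textbf{2020 Mathematics Subject Classification.} Primary 82B44. Secondary 35J10, 35P25, 47B80, 81Q10.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A random potential in the plane is expected to stop every wave packet, however weak the disorder. On the line, this rule has a known exception. An impurity can be reflectionless at a particular energy, and a wave of that energy then passes through any arrangement of such impurities. Only one reflection coefficient has to vanish. In the plane a wave can be scattered in a continuum of directions, so the corresponding requirement consists of infinitely many conditions. Can a smooth impurity of one sign satisfy all of them? Can a two-dimensional Anderson Hamiltonian without magnetic field fail to be dynamically localized? If so, how fast can its wave packets spread?

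Our model is the Bernoulli--Anderson Hamiltonian
\begin{equation}\label{eq:model}
 H_\omega=-\Delta-\sum_{j\in\Z^2}\omega_j\,u(x-j)\qquad\text{on }L^2(\R^2).
\end{equation}
The function $u\ge0$ is smooth, positive at the origin, and supported in $B_{1/4}$, where $B_\rho$ denotes the open disk of radius $\rho$ about the origin. The variables $\omega_j\in\{0,1\}$ are independent, identically distributed and not constant. The operator is \emph{dynamically localized} in an interval $I$ if, almost surely, all moments of the position in the state $e^{-\ii tH_\omega}\mathbf 1_I(H_\omega)\phi$ are bounded in time for every compactly supported $\phi$. A second moment of order $t$ is called diffusive, and one of order $t^2$ ballistic. For a bounded potential and a smooth compactly supported initial state, the growth is at most ballistic \cite{RS}.

The scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan predicts localization at all energies in two dimensions \cite{AALR}. A recent preprint of OpenAI obtains pure point spectrum on $\Z^2$ for the uniform single-site law at every positive disorder \cite{OAI2}. A companion preprint obtains absolutely continuous spectrum at weak disorder in dimension at least three \cite{OAI3}. In the continuum, Bourgain and Kenig proved localization at the bottom of the spectrum for Bernoulli couplings \cite{BK}. Germinet and Klein proved dynamical localization there for every Anderson Hamiltonian, with any nondegenerate single-site law of bounded support \cite{GK}. Their class includes \eqref{eq:model}.

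In one dimension, Dunlap, Wu and Phillips found superdiffusive transport in the random dimer model \cite{DWP}, and Jitomirskaya, Schulz-Baldes and Stolz proved it \cite{JSS}. For continuum Bernoulli--Anderson models on the line, Damanik, Sims and Stolz proved dynamical localization away from a discrete set of critical energies \cite{DSS}. Damanik, Lenz and Stolz showed that a critical energy can give a growth exponent of at least $3/2$ for the time-averaged second moment \cite{DLS}. These are the closest predecessors of our result. Their proofs use transfer matrices.

The rigorous examples of delocalization in two dimensions rely on other mechanisms. Germinet, Klein and Schenker used the Hall conductance of the random Landau Hamiltonian \cite{GKS}, and Panati, Rojas-Molina and Rossi treated disordered Chern insulators \cite{PRR}. Both require broken time-reversal symmetry. In trimmed lattice models, an extended state can vanish at every site that carries a random variable \cite{ES,HKK1}. Hislop, Kirsch and Krishna used the same property for point interactions in $\R^3$ \cite{HKK2}. Unique continuation excludes such states for \eqref{eq:model}. In the physics literature, extended states on planar lattices have been produced by correlations of infinite range \cite{Hilke} and by transparent impurities that also modify the hopping \cite{CGV}. To our knowledge, it has remained open whether any Anderson Hamiltonian on $L^2(\R^2)$, in the sense of \cite[Definition~1.1]{GK}, has unbounded wave-packet spreading at finite energy.

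We answer this question affirmatively, with a rate arbitrarily close to the ballistic one. Fix $0<\varepsilon<1$ and a finite set $\Xi$ of nonzero wave vectors. Theorem~\ref{thm:main} gives a function $u$ and a compactly supported state $\phi$ such that, for every $\xi\in\Xi$, every configuration $\omega$ and all large $t$,
\begin{equation}\label{eq:intro}
 \int_{|x-2t\xi|\le t^{1-\varepsilon/2}}\bigl|e^{-\ii tH_\omega}\phi\bigr|^2\,dx\ge c\,t^{-\varepsilon}.
\end{equation}
Thus, the particle follows a free trajectory with probability at least $ct^{-\varepsilon}$, and its mean square displacement is at least of order $t^{2-\varepsilon}$. No average over time or disorder is taken. The estimate remains valid if $\phi$ is first projected onto any spectral neighborhood of $|\xi|^2$. The single-site potential is specially constructed, and we make no assertion about the spectral type near these energies.

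The proof requires an impurity that is transparent to high order in the wave vector. Grinevich and Novikov constructed Schwartz potentials that are transparent in all directions at one energy, and showed that exponential decay is then impossible \cite{GN}. Bonnet-Ben Dhia, Chesnel and Nazarov cancelled the far field in finitely many directions, and observed that cancellation in the forward direction forces the whole exterior scattered field to vanish \cite[\S4.3]{BCN}. King, Horsley and Philbin designed scattering-free gratings for one plane wave by prescribing its phase \cite{KHP}. Hovsepyan and Vogelius gave conditions under which a homogeneous inclusion scatters every plane wave \cite{HV}. Here we need a compactly supported potential of one sign that leaves all the waves $x^\alpha e^{\ii\xi\cdot x}$, $|\alpha|<N$, unchanged outside its support. These waves include derivatives with respect to the energy.

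The impurity has three concentric parts. The outer part is a weak radial well. We continue the prescribed waves inward through it, which gives exact solutions in the punctured plane. The middle part is a ring of width $m^{-1}$ and depth of order $m^2$. Its profile places a radial mode and several modes of large angular momentum at the same energy. A small modulation couples them, and as $m\to\infty$ the ring acts as an arbitrary finite system of oscillators attached to a circle. The inner part screens the center of the disk. We choose the oscillators so that the limiting system reproduces the outer solutions. For finite $m$, we remove the error by changing the potential inside the outer well. As in Corvino's gluing construction \cite{Corvino}, a finite-dimensional obstruction remains, and we cancel it by tuning parameters.

Section~\ref{sec:prelim} defines transparency and records the conservation laws. Theorem~\ref{thm:transport} in Section~\ref{sec:dynamics} derives the transport bound from transparency. Section~\ref{sec:ring} determines the limit of the ring, and Section~\ref{sec:gluing} treats the outer solution and the gluing. Section~\ref{sec:construction} constructs the impurity in Theorem~\ref{thm:transparent} and proves \eqref{eq:intro} in Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} describes the scope of the mechanism. Appendix~\ref{app:inverse} contains the linear analysis used in the gluing.

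\section{Polynomial plane waves and conserved fluxes}\label{sec:prelim}

We collect the prescribed waves in one vector. Transparency then becomes a system of equations with a common scalar potential.

\subsection{Transparent potentials}

Let $\Xi\subset\R^2\setminus\{0\}$ be finite and nonempty, and let $N\ge1$. Set
\[
 \mathcal P:=\operatorname{span}_\C\bigl\{x^\alpha e^{\pm\ii\xi\cdot x}:\ \xi\in\Xi,\ |\alpha|<N\bigr\},\qquad M:=\dim\mathcal P.
\]
This space is invariant under conjugation, translations and $\Delta$. Choose a basis of real functions and arrange it in a column $\pp:\R^2\to\R^M$. There is a real matrix $J$ such that
\[
 -\Delta\pp=J\pp,\qquad \spec J=\{|\xi|^2:\xi\in\Xi\}\subset(0,\infty).
\]
The matrix $J$ need not be diagonalizable. Triangularizing it shows that, for a real scalar operator $H$ acting componentwise, the equation $HU=JU$ has a nonzero solution if and only if $H$ has an eigenvalue in $\spec J$. A dot denotes the bilinear product of vectors, and $\top$ denotes transposition.

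We call a real potential $V\in C_c^\infty(B_\rho)$ \emph{transparent of order $N$ at $\Xi$} if there is a smooth $\Psi:\R^2\to\R^M$ such that
\begin{equation}\label{eq:transparent}
 (-\Delta+V)\Psi=J\Psi,\qquad \Psi-\pp\in C_c^\infty(B_\rho;\R^M).
\end{equation}
This property does not depend on the basis. A translate of $V$ is again transparent, in a correspondingly larger disk. For $\lambda>0$, the potential $\lambda^2V(\lambda x)$ is transparent at $\lambda\Xi$ in the disk $B_{\rho/\lambda}$.

\subsection{Flux identities}

Write $x=e^s(\cos\theta,\sin\theta)$, with $(s,\theta)$ in the cylinder $\Cyl=\R\times\T$ and $\T=\R/2\pi\Z$. Then $|x|^2\Delta=\Delta_\Cyl:=\partial_s^2+\partial_\theta^2$. We identify $\T$ with the unit circle $\{s=0\}$. For a function $\Psi$ with values in $\R^M$, define the skew-symmetric flux matrix
\[
 \Omega_s(\Psi):=\int_\T\bigl(\Psi\,\partial_s\Psi^\top-\partial_s\Psi\,\Psi^\top\bigr)(s,\theta)\,d\theta.
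\]
For real symmetric $G$, put $\mathcal T(G):=JG-GJ^\top$. Finally, set
\[
 \mathfrak S:=\{S\in\R^{M\times M}:\ S^\top=-S,\ J^\top S=SJ\}.
\]

\begin{lemma}\label{lem:flux}
Let $V$ and $\Psi$ be real and smooth.
\begin{itemize}
\item[(a)] If $(-\Delta+V)\Psi=J\Psi$ for $e^a\le|x|\le e^b$, then
\[
 \Omega_b(\Psi)-\Omega_a(\Psi)=\mathcal T\Bigl(\int_{e^a<|x|<e^b}\Psi\Psi^\top dx\Bigr).
\]
For a solution in a disk, the same identity holds without the inner boundary term.
\item[(b)] One has $\Omega_s(\Psi)\in\Ran\mathcal T$ if and only if $\int_\T S\Psi\cdot\partial_s\Psi\,d\theta=0$ for all $S\in\mathfrak S$.
\item[(c)] Suppose that $V$ and $\Psi-\pp$ belong to $C_c^\infty(\R^2)$, and put $f=(-\Delta+V-J)\Psi$. Then $\int_{\R^2}S\Psi\cdot f\,dx=0$ for all $S\in\mathfrak S$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows by integrating $\Psi\Delta\Psi^\top-\Delta\Psi\,\Psi^\top=\mathcal T(\Psi\Psi^\top)$. If $S$ is skew-symmetric, then $SJ-J^\top S$ is symmetric and $\operatorname{tr}(S\mathcal T(G))=\operatorname{tr}((SJ-J^\top S)G)$. Hence $\mathfrak S$ is the orthogonal complement of $\Ran\mathcal T$ among skew-symmetric matrices. Since $\operatorname{tr}(S\Omega_s(\Psi))=2\int_\T S\Psi\cdot\partial_s\Psi\,d\theta$, this proves (b).

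For $S\in\mathfrak S$, both $S$ and $SJ$ are skew-symmetric. Thus $\operatorname{div}(S\Psi\cdot\nabla\Psi)=-S\Psi\cdot f$. Integrate over a large disk. The boundary term vanishes by (a) and (b) applied to $\pp$, which proves (c).
\end{proof}

\section{Wave-packet dynamics among transparent impurities}\label{sec:dynamics}

We now show that transparency implies transport. The argument is deterministic and applies to any arrangement of impurities with disjoint supports.

\begin{assumption}\label{ass:transparent}
Let $0<\varepsilon<1$ and $N\ge2+4/\varepsilon$. The potential $V\in C_c^\infty(B_\rho)$ is transparent of order $N$ at $\Xi$. The set $X\subset\R^2$ is such that the disks $a+B_\rho$, $a\in X$, are disjoint.
\end{assumption}

Put $H_X:=-\Delta+\sum_{a\in X}V(\cdot-a)$. For $p=c\cdot\pp\in\mathcal P$, define the corrector $\mathcal Rp:=c\cdot(\Psi-\pp)$. It is supported in $B_\rho$, and \eqref{eq:transparent} gives
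\begin{equation}\label{eq:corrector}
 (-\Delta+V)\mathcal Rp=-Vp+\mathcal R(-\Delta p).
\end{equation}
Fix $\xi\in\Xi$. For $k\in\R^2$, let $p_k\in\mathcal P$ be the Taylor polynomial of degree $N-1$ of $k\mapsto e^{\ii k\cdot x}$ at $\xi$. Set
\begin{equation}\label{eq:psik}
 \psi_k^X(x):=e^{\ii k\cdot x}+\sum_{a\in X}e^{\ii k\cdot a}(\mathcal Rp_k)(x-a).
\end{equation}

\begin{theorem}\label{thm:transport}
Under Assumption~\ref{ass:transparent}, the function $\psi_\xi^X$ is a bounded solution of $H_X\psi=|\xi|^2\psi$. Let $\phi\in L^2(\R^2)$ have compact support, and let $F$ be a bounded Borel function equal to one near $|\xi|^2$. There are constants $c,C,t_0>0$, independent of $X$, such that
\begin{equation}\label{eq:transport}
 \bigl\|\mathbf 1_{\{|x-2t\xi|\le t^{1-\varepsilon/2}\}}\,e^{-\ii tH_X}F(H_X)\phi\bigr\|
 \ge c\,|\langle\psi_\xi^X,\phi\rangle|\,t^{-\varepsilon/2}-Ct^{-\varepsilon},\qquad t\ge t_0.
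\end{equation}
\end{theorem}

\begin{proof}
All constants in this proof are independent of $X$.

\textit{Step 1: the residual.} By \eqref{eq:corrector} and the disjointness of the disks,
\[
 (H_X-|k|^2)\psi_k^X=\sum_{a\in X}e^{\ii k\cdot a}r_k(\cdot-a),\qquad
 r_k:=V(e^{\ii k\cdot x}-p_k)+\mathcal R\bigl((-\Delta-|k|^2)p_k\bigr).
\]
The $\mathcal P$-valued polynomial $(-\Delta-|k|^2)p_k$ equals $(-\Delta-|k|^2)(p_k-e^{\ii k\cdot x})$, so it vanishes to order $N$ at $k=\xi$. The same is therefore true of $r_k$. This proves the first assertion. It also shows that
\[
 \psi_k^X=e^{\ii k\cdot x}b_0(x,k),\qquad (H_X-|k|^2)\psi_k^X=e^{\ii k\cdot x}b_1(x,k),
\]
where, uniformly in $x$ and for $|k-\xi|\le\delta\le1$,
\begin{equation}\label{eq:symbols}
 |\partial_k^\alpha b_0|\le C_\alpha,\qquad |\partial_k^\alpha b_1|\le C_\alpha\delta^{N-|\alpha|}.
\end{equation}

\textit{Step 2: the wave packet.} Choose $h\in C_c^\infty(B_1)$ with integral one, and put $h_\delta(k)=\delta^{-1}h((k-\xi)/\delta)$. For an amplitude satisfying $|\partial_k^\alpha b|\le C_\alpha\delta^{-|\alpha|}$, set
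\[
 I_b(t,x):=\int_{\R^2}e^{\ii(k\cdot x-t|k|^2)}b(x,k)h_\delta(k)\,dk .
\]
Then $|I_b|\le C\delta$. Substitute $k=\xi+\delta k'$. If $|x-2t\xi|\ge4\delta|t|$, the gradient of the phase in $k'$ is at least $\delta|x-2t\xi|/2$ on $B_1$, and its second derivatives are at most this number. Repeated integration by parts gives, for every $j$,
\begin{equation}\label{eq:tail}
 |I_b(t,x)|\le C_j\,\delta\,(\delta|x-2t\xi|)^{-j}\qquad\text{if }|x-2t\xi|\ge4\delta|t|.
\end{equation}
In particular, $\|I_b(t)\|\le C(1+\delta^2|t|)$.

Put $U(t):=I_{b_0}(t)$. Then $\|U(0)\|\le C$ and $(H_X-\ii\partial_t)U=I_{b_1}$. By \eqref{eq:symbols} and Duhamel's formula,
\begin{equation}\label{eq:duhamel}
 \|e^{-\ii tH_X}U(0)-U(t)\|\le C\delta^N(1+|t|)^2,\qquad t\in\R.
\end{equation}
Choose $F_0\in C_c^\infty(\R)$ equal to one near $|\xi|^2$ and supported where $F=1$. Write $F_0(E)=\int\check F_0(t)e^{-\ii tE}\,dt$. For small $\delta$ we have $\int\check F_0(t)U(t)\,dt=U(0)$, so \eqref{eq:duhamel} gives $\|(1-F_0(H_X))U(0)\|\le C\delta^N$. Since $1-\overline F=(1-\overline F)(1-F_0)$, it follows that
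\begin{equation}\label{eq:overlap}
 |\langle U(0),F(H_X)\phi\rangle|\ge|\langle U(0),\phi\rangle|-C\delta^N
 \ge\delta\,|\langle\psi_\xi^X,\phi\rangle|-C\delta^2 .
\end{equation}
In the last inequality we used $\int h_\delta=\delta$ and the Lipschitz continuity of $k\mapsto\langle\psi_k^X,\phi\rangle$.

\textit{Step 3: conclusion.} For large $t$, take $\delta=t^{-\varepsilon/2}/4$. The set in \eqref{eq:transport} is then $O_t:=\{|x-2t\xi|\le4\delta t\}$. By \eqref{eq:tail}, the norm of $U(t)$ outside $O_t$ is at most $C_j(\delta^2t)^{1-j}$. This is $O(\delta^2)$ for large $j$, because $\delta^2t=t^{1-\varepsilon}/16$. The choice of $N$ gives $\delta^Nt^2=O(\delta^2)$. Hence $e^{-\ii tH_X}U(0)$ has norm $O(\delta^2)$ outside $O_t$. By unitarity,
\[
 |\langle U(0),F(H_X)\phi\rangle|\le C\|\mathbf 1_{O_t}e^{-\ii tH_X}F(H_X)\phi\|+C\delta^2 .
\]
Comparison with \eqref{eq:overlap} proves \eqref{eq:transport}.
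\end{proof}

\section{The thin high-contrast ring}\label{sec:ring}

In this section, we realize a finite system of oscillators coupled to the unit circle as a limit of attractive potentials. The ring has a P\"oschl--Teller profile. Its zero-energy modes are the spherical harmonics of one degree, which lie in different angular sectors.

\subsection{The degenerate modes}

Fix an even integer $\ell\ge2$. The map $(r,\vartheta)\mapsto(\sech r\cos\vartheta,\sech r\sin\vartheta,\tanh r)$ identifies the cylinder conformally with the unit sphere minus its poles. The area element is $dS=\sech^2r\,dr\,d\vartheta$. The spherical harmonics of degree $\ell$ solve
\[
 \bigl(-\partial_r^2-\partial_\vartheta^2-\ell(\ell+1)\sech^2r\bigr)Z=0.
\]
Let $Z_0(r)$ be the Legendre polynomial of degree $\ell$ evaluated at $\tanh r$. Since $\ell$ is even, $Z_0(0)\ne0$ and $Z_0-1$ decays exponentially at both ends. Let $Z_1,\dots,Z_{2\ell}$ be the remaining harmonics
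\[
 \pi^{-1/2}\phi_j(r)\cos j\vartheta,\qquad \pi^{-1/2}\phi_j(r)\sin j\vartheta,\qquad 1\le j\le\ell.
\]
Here $\phi_j$ is the associated Legendre function of order $j$ at $\tanh r$, normalized in $L^2(\R)$. It decays exponentially and is an eigenfunction of $\mathsf h:=-\partial_r^2-\ell(\ell+1)\sech^2r$ with eigenvalue $-j^2$. The zero-energy solution $Z_0$ has $\ell$ zeros, so $\mathsf h$ has no other negative spectrum. Integration by parts gives $\int Z_0\phi_j\,dr=0$. Write $\mathfrak h$ for the quadratic form of $\mathsf h$.

The first part of the next lemma is the transversality property of the round sphere \cite{CdV}.

\begin{lemma}\label{lem:harmonics}
The following hold.
\begin{itemize}
\item[(a)] The products $Z_iZ_j$, $0\le i\le j\le2\ell$, are linearly independent.
\item[(b)] If $f\in H^1(\R)$ is orthogonal to $\phi_1,\dots,\phi_\ell$ and $\lambda=f(0)/Z_0(0)$, then $\|(f-\lambda Z_0)'\|^2\le C\mathfrak h(f)$.
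\end{itemize}
\end{lemma}

\begin{proof}
The span of the products is invariant under rotations of the sphere. It contains $Z_0^2,\phi_1^2,\dots,\phi_\ell^2$. These are even polynomials of degree $2\ell$ in $\tanh r$, and they vanish at $1$ to the distinct orders $0,\dots,\ell$. Hence they span all even polynomials of degree at most $2\ell$. The span of the products therefore contains all spherical harmonics of degrees $0,2,\dots,2\ell$. These form a space of dimension $(\ell+1)(2\ell+1)$, which is the number of products. This proves (a).

For (b), let $\mathcal H$ be the space of functions in $H^1_{\rm loc}(\R)$ for which $\|f\|_{\mathcal H}^2=\int(|f'|^2+|f|^2\sech^2r)\,dr$ is finite. The space $H^1(\R)$ is dense in $\mathcal H$, and $|f(r)|\le C(1+|r|)^{1/2}\|f\|_{\mathcal H}$. Consequently,
\[
 \mathfrak h_+(f):=\mathfrak h(f)+2\sum_{j=1}^\ell j^2|\langle f,\phi_j\rangle|^2
\]
is a compact perturbation of $\|f\|_{\mathcal H}^2$. It is at least $\sum j^2|\langle f,\phi_j\rangle|^2$ on $H^1(\R)$, and hence on $\mathcal H$. A null vector is thus orthogonal to every $\phi_j$ and solves $\mathsf hf=0$. Every solution not proportional to $Z_0$ grows linearly, so the null space is spanned by $Z_0$. It follows that $\mathfrak h_+$ is coercive on the closed complement $\{f(0)=0\}$. For $f$ as in (b), we have $\mathfrak h(f)=\mathfrak h_+(f-\lambda Z_0)$, which gives the assertion.
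\end{proof}

\subsection{The limit of the modulated ring}

Let $g\in C^\infty(\T;\R^{2\ell})$, and let $D$ be a real symmetric matrix of order $2\ell$. By Lemma~\ref{lem:harmonics}(a), there are smooth real functions $b_i$ and $a_D$ on the sphere, with $a_D$ linear in $D$, such that for $1\le i,j,k\le2\ell$,
\begin{equation}\label{eq:moments}
 \int b_iZ_0Z_j\,dS=2\pi\delta_{ij},\qquad \int b_iZ_jZ_k\,dS=0,\qquad \int a_DZ_jZ_k\,dS=D_{jk}.
\end{equation}
For an integer $m\ge1$, define on $\Cyl$
\begin{equation}\label{eq:ring}
\begin{aligned}
 P_m^{g,D}&:=\sech^2(ms)\Bigl[\sqrt m\sum_{i=1}^{2\ell}g_i(\theta)b_i(ms,m\theta)+a_D(ms,m\theta)\Bigr],\\
 Q_m^{g,D}&:=-\ell(\ell+1)m^2\sech^2(ms)+P_m^{g,D}.
\end{aligned}
\end{equation}
For bounded $g$ and $D$, the potential $Q_m^{g,D}$ is negative when $m$ is large. The functions $z_{m,i}:=\sqrt m\,Z_i(ms,m\theta)$, $1\le i\le2\ell$, are orthonormal in $L^2(\Cyl)$ and concentrate on $\{s=0\}$. We denote the column with these entries by $z_m$.

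\begin{proposition}\label{prop:ring}
Let $g_m\to g$ in $C^1(\T)$ and $D_m\to D$ along a sequence $m\to\infty$. Suppose that the real smooth functions $\psi_m$ are supported in a fixed compact subset of $\Cyl$, that
\[
 (-\Delta_\Cyl+Q_m^{g_m,D_m})\psi_m=f_m,
\]
and that $\psi_m$ and $f_m$ are bounded in $L^2(\Cyl)$. Along a subsequence, $f_m\rightharpoonup f$ and $\psi_m-c\cdot z_m\to\psi$ in $L^2(\Cyl)$, where $c\in\R^{2\ell}$ and $\psi\in H^1(\Cyl)$ satisfy
\begin{equation}\label{eq:ringlimit}
 -\Delta_\Cyl\psi+(c\cdot g)\,\delta_{\{s=0\}}=f,\qquad
 \int_\T g\,\psi(0,\theta)\,d\theta+Dc=\lim_{m\to\infty}\int_\Cyl f_mz_m .
\end{equation}
\end{proposition}

\begin{proof}
Write $P_m=P_m^{g_m,D_m}$, $\mathsf A_m=-\Delta_\Cyl-\ell(\ell+1)m^2\sech^2(ms)$ and $W=\sqrt m\sech(ms)$. Then
\begin{equation}\label{eq:Pbound}
 |P_m|\le Cm^{-1/2}W^2,\qquad W\le\sqrt m.
\end{equation}
On the form domain, put $[\psi]^2:=\|\psi\|^2+\langle|\mathsf A_m|\psi,\psi\rangle$.

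\textit{Step 1: decomposition.} The functions $e_{j,k}=\sqrt{m/2\pi}\,\phi_j(ms)e^{\ii k\theta}$, $1\le j\le\ell$, $k\in\Z$, are orthonormal eigenfunctions of $\mathsf A_m$ with eigenvalues $k^2-j^2m^2$. Those with $|k|=jm$ have the same span as the $z_{m,i}$. Decompose $\psi\in H^1(\Cyl)$ orthogonally as
\[
 \psi=c\cdot z_m+\psi^{\rm b}+\psi^{\rm c},\qquad \psi^{\rm b}=\sum_{|k|\ne jm}\alpha_{j,k}e_{j,k},
\]
where $\psi^{\rm c}$ is orthogonal to all $e_{j,k}$. Since $|k^2-j^2m^2|\ge m\bigl||k|-jm\bigr|$,
\begin{equation}\label{eq:boundpart}
 m\sum_{j,k}\bigl||k|-jm\bigr|\,|\alpha_{j,k}|^2\le[\psi^{\rm b}]^2,\qquad
 \|W\psi^{\rm b}\|\le\sqrt m\,\|\psi^{\rm b}\|\le[\psi^{\rm b}].
\end{equation}
Set
\[
 \lambda(\theta):=\psi^{\rm c}(0,\theta)/Z_0(0),\qquad
 \widetilde\psi:=\psi^{\rm c}-\lambda(\theta)\bigl(Z_0(ms)-1\bigr).
\]
Then $\widetilde\psi(0,\cdot)=\lambda$. Rescaling Lemma~\ref{lem:harmonics}(b) and integrating in $\theta$ gives
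\begin{equation}\label{eq:contpart}
 \|\partial_s\widetilde\psi\|+\|\partial_\theta\psi^{\rm c}\|\le C[\psi^{\rm c}].
\end{equation}
Moreover, $\|\widetilde\psi-\psi^{\rm c}\|\le Cm^{-1/2}\|\lambda\|_{L^2(\T)}$ and $\|\lambda\|_{L^2(\T)}^2\le\|\widetilde\psi\|\|\partial_s\widetilde\psi\|$. These inequalities imply $\|\lambda\|_{L^2(\T)}\le C[\psi^{\rm c}]$. Since $\psi^{\rm c}-\lambda Z_0(ms)=\widetilde\psi-\lambda$ and $\int W^2|s|\,ds=C/m$, we obtain
\begin{equation}\label{eq:trace}
 \|\widetilde\psi-\psi^{\rm c}\|+\|W(\psi^{\rm c}-\lambda Z_0(ms))\|\le Cm^{-1/2}[\psi^{\rm c}],\qquad
 \|W\psi^{\rm c}\|\le C[\psi^{\rm c}].
\end{equation}

\textit{Step 2: compactness.} Apply the decomposition to $\psi_m$, and put $\psi_m^\perp=\psi_m^{\rm b}+\psi_m^{\rm c}$. Test the equation with $\operatorname{sgn}(\mathsf A_m)\psi_m^\perp$. This function has no component along $z_m$ and has the same norm $[\,\cdot\,]$ as $\psi_m^\perp$. By \eqref{eq:Pbound}, \eqref{eq:boundpart} and \eqref{eq:trace},
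\[
 [\psi_m^\perp]^2\le\|\psi_m\|^2+\|f_m\|\|\psi_m\|
 +Cm^{-1/2}\bigl(\sqrt m\,|c_m|+[\psi_m^\perp]\bigr)[\psi_m^\perp].
\]
Thus $[\psi_m^\perp]$ is bounded. The three functions $\psi_m-c_m\cdot z_m$, $\psi_m^{\rm c}$ and $\widetilde\psi_m$ differ by $O(m^{-1/2})$ in $L^2$. The norm of the first outside a fixed compact set tends to zero. By \eqref{eq:contpart}, translations in $\theta$ are controlled for the second and translations in $s$ for the third. The Kolmogorov--Riesz theorem gives a subsequence along which all three converge in $L^2$ to a function $\psi$, and $\psi\in H^1(\Cyl)$ by \eqref{eq:contpart}. We may also assume that $c_m\to c$ and $f_m\rightharpoonup f$. The trace inequality applied to $\widetilde\psi_m-\psi$ gives $\lambda_m\to\psi(0,\cdot)$ in $L^2(\T)$. Hence
\begin{equation}\label{eq:traceconv}
 \|W(\psi_m^{\rm c}-\psi(0,\theta)Z_0(ms))\|\longrightarrow0.
\end{equation}

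\textit{Step 3: the coupling terms.} Let $\Gamma$ be a smooth periodic function. For $\lambda\in L^1(\T)$, the integral $\int\lambda(\theta)\Gamma(m\theta)\,d\theta$ tends to $\int\lambda\,d\theta$ times the mean of $\Gamma$. If this mean is zero and $\lambda\in C^1$, the integral is $O(m^{-1}\|\lambda\|_{C^1})$. Integrate first in $r=ms$ and use \eqref{eq:moments}. For $\lambda\in L^2(\T)$, we find
\begin{equation}\label{eq:couplings}
 \int_\Cyl P_mz_{m,i}\,\lambda(\theta)Z_0(ms)\longrightarrow\int_\T g_i\lambda\,d\theta,\qquad
 \int_\Cyl P_mz_{m,i}z_{m,j}\longrightarrow D_{ij}.
\end{equation}
In the second integral, the terms containing $g_m$ are $\sqrt m\,O(m^{-1})$ by the middle condition in \eqref{eq:moments}.

We claim that $\int P_mz_{m,i}\psi_m^{\rm b}\to0$. Put $\beta_{j,k}=m^{-1/2}\int P_mz_{m,i}e_{j,k}$. Bessel's inequality and \eqref{eq:Pbound} give $\sum|\beta_{j,k}|^2\le C$. For $k=\pm jm+n$ with $n$ fixed,
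\[
 \beta_{j,k}=\frac1{\sqrt{2\pi}}\sum_l\int_\T g_{m,l}(\theta)e^{\ii n\theta}\,\Gamma_l(m\theta)\,d\theta+O(m^{-1/2}),
 \qquad
 \Gamma_l(\vartheta):=\int_\R b_lZ_i\phi_je^{\pm\ii j\vartheta}\sech^2r\,dr .
\]
Each $\Gamma_l$ has mean zero by \eqref{eq:moments}, so these coefficients tend to zero. By \eqref{eq:boundpart}, the terms of $\sum\sqrt m\,\alpha_{j,k}\beta_{j,k}$ with $\bigl||k|-jm\bigr|>n_0$ contribute at most $Cn_0^{-1/2}$. Letting $m\to\infty$ and then $n_0\to\infty$ proves the claim.

\textit{Step 4: the limiting equations.} Since $\mathsf A_mz_m=0$, we have $\int f_mz_m=\int P_mz_m\psi_m$. By \eqref{eq:Pbound} and \eqref{eq:traceconv}, we may replace $\psi_m^{\rm c}$ in this integral by $\psi(0,\theta)Z_0(ms)$, with an error tending to zero. Step~3 then gives the second identity in \eqref{eq:ringlimit}.

Let $\varphi\in C_c^\infty(\Cyl)$ be independent of $s$ near $s=0$, and test the equation with $\varphi_m=\varphi Z_0(ms)$. Then $\varphi_m\to\varphi$ and $\mathsf A_m\varphi_m\to-\Delta_\Cyl\varphi$ in $L^2$. Also $\int P_m\psi_m^\perp\varphi_m=O(m^{-1/2})$, because $\|W\varphi_m\|$ is bounded. Using $\psi_m\rightharpoonup\psi$ and \eqref{eq:couplings}, we obtain
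\[
 \int_\Cyl\nabla\psi\cdot\nabla\varphi+\int_\T(c\cdot g)\varphi(0,\theta)\,d\theta=\int_\Cyl f\varphi .
\]
Such test functions are dense in $H^1(\Cyl)$. This proves the first identity.
\end{proof}

\section{Gluing on an annulus}\label{sec:gluing}

We next construct the outer part of the impurity. Its purpose is to deform the free waves so that one scalar potential can correct all $M$ of them at once.

\subsection{The outer solution}

Fix $q_0\in C_c^\infty((1,4);[0,1])$ equal to one near $[2,3]$. For $0<\nu\le1/2$, set
\[
 q:=-\nu^2q_0,\qquad L:=-\Delta_\Cyl+q(s)-e^{2s}J,\qquad A:=[2,3]\times\T.
\]
Write $L^\top$ for the same operator with $J^\top$ in place of $J$. The equation $L\Psi=0$ means that $(-\Delta+|x|^{-2}q)\Psi=J\Psi$. The Fourier coefficients in $\theta$ then solve
\begin{equation}\label{eq:ode}
 \widehat\Psi_n''=(n^2+q-e^{2s}J)\widehat\Psi_n .
\end{equation}
In particular, a solution for $L$ or $L^\top$ is determined by its Cauchy data on one circle.

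The function $\pp$ is entire in $(s,\theta)$. Its Cauchy data on $\{s=4\}$ therefore have Fourier coefficients that decay faster than every exponential. On a bounded interval, solutions of \eqref{eq:ode} grow by a factor of at most $Ce^{C|n|}$. Hence there is a real smooth solution $\Psi^*$ on all of $\Cyl$ with
\[
 L\Psi^*=0,\qquad \Psi^*=\pp\quad\text{for }s\ge4.
\]
As $\nu\to0$, it converges locally uniformly to $\pp$. By Lemma~\ref{lem:flux}(a),
\begin{equation}\label{eq:Gstar}
 \Omega_0(\Psi^*)=\mathcal T(G^*),\qquad
 G^*:=\int_{|x|<e^4}\pp\pp^\top dx-\int_{1<|x|<e^4}\Psi^*(\Psi^*)^\top dx .
\end{equation}
The matrix $G^*$ tends to the positive definite matrix $\int_{B_1}\pp\pp^\top dx$. From now on, we fix $\nu$ so small that $G^*>0$.

Put $\partial:=\partial_s-\ii\partial_\theta$ and $\bar\partial:=\partial_s+\ii\partial_\theta$.

\begin{lemma}\label{lem:span}
At every point of $A$, the vectors $\bar\partial^b\Psi^*$, $b\ge0$, span $\C^M$.
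\end{lemma}

\begin{proof}
\textit{Step 1: series expansion.} Put $\mu_n=\sqrt{n^2-\nu^2}$ for $n\ne0$, and $\mu_0=\ii\nu$. For $n\ne0$, the number $|n|-\mu_n$ lies in $[\nu^2/(2|n|),1/2)$ and is strictly decreasing in $|n|$. With $(a)_j=a(a+1)\cdots(a+j-1)$, define
\[
 F_n^\pm(s):=\sum_{j\ge0}\frac{(-J/4)^j}{j!\,(1\pm\mu_n)_j}\,e^{(\pm\mu_n+2j)s}.
\]
These commuting matrices solve \eqref{eq:ode} with $q=-\nu^2$, and $(F_n^+)'F_n^--F_n^+(F_n^-)'=2\mu_nI$. Thus, near $[2,3]$,
\[
 \widehat\Psi^*_n=F_n^+a_n^++F_n^-a_n^-,\qquad a_n^\pm\in\C^M.
\]
Since $|(1\pm\mu_n)_j|\ge c_\nu/(1+|n|)$, the matrices $F_n^\pm$ and their derivatives grow at most exponentially in $|n|$ on compact sets. The Wronskian formula shows that $a_n^\pm$ decays faster than every exponential. The resulting double series for $\Psi^*$ therefore converges absolutely and locally uniformly for $(s,\theta)\in\C^2$.

\textit{Step 2: separation of frequencies.} Suppose that $c\in\C^M$ satisfies $c\cdot\bar\partial^b\Psi^*(s_0,\theta_0)=0$ for all $b$. Then the sum of the series for $c\cdot\Psi^*$ vanishes at $(s_0+\ii\sigma,\theta_0-\sigma)$ for all real $\sigma$. Its term with indices $(n,\pm,j)$ is a nonzero multiple of
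\[
 (c\cdot J^ja_n^\pm)\,e^{\ii(\pm\mu_n+2j-n)\sigma}.
\]
The terms with $n\ne0$ have real frequencies and a bounded sum. The terms with $n=0$ add up to $e^{-\nu\sigma}f_+(\sigma)+e^{\nu\sigma}f_-(\sigma)$ with periodic $f_\pm$, so they vanish separately. We are left with an absolutely convergent almost periodic series whose sum is zero.

Let $n\ge M$ and $0\le j<M$. Reduction modulo one shows that the frequency $\pm\mu_n+2j-n$ can recur only for the index $-n$ and the same sign. This would require $j=j'+n$ with $j'\ge0$, which is impossible. Hence $c\cdot J^ja_n^\pm=0$. By the Cayley--Hamilton theorem, $a_n^\pm$ belongs to the $J$-invariant subspace $\{a:c\cdot J^ja=0\text{ for all }j\ge0\}$. By \eqref{eq:ode}, so does $\widehat\Psi^*_n(s)$ for every $s$.

\textit{Step 3: conclusion.} Put $p=c\cdot\pp$ and $z=x_1+\ii x_2$. By Step~2, the angular Fourier coefficients of $p$ with $n\ge M$ vanish on large circles, and hence on all circles. In the Taylor series of $p$, the coefficient of each $\bar z^b$ is therefore a polynomial in $z$. On the other hand, this coefficient is a sum of polynomials times the exponentials $e^{\ii(\xi_1-\ii\xi_2)z/2}$, $\xi\in\Xi\cup(-\Xi)$. Their exponents are distinct and nonzero, so the coefficient vanishes. Thus $p=0$ and $c=0$.
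\end{proof}

\subsection{Exact gluing modulo a finite-dimensional space}

Let $\mathcal F$ be the space of real smooth functions on $\Cyl$ supported in $A$. Fix a smooth function $\chi(s)$ equal to one near $(-\infty,2]$ and to zero near $[3,\infty)$. Fix also a nonzero function $0\le\eta\in C_c^\infty((2,3))$. Define
\[
 \mathcal K:=\{\varphi\in L^2(A;\R^M):\ L^\top\varphi=0\ \text{and}\ \varphi\cdot\Psi^*=0\ \text{in the interior of }A\}.
\]
Its elements are smooth in the interior. By uniqueness for the Cauchy problem, $(\varphi,\kappa)_\eta:=\int_A\eta\,\varphi\cdot\kappa$ is an inner product on $\mathcal K$.

We use the Nash--Moser theorem in the following form \cite[Part~III, Theorem~1.1.3]{Hamilton}. Let $\mathcal N$ be a smooth tame map between tame Fr\'echet spaces, with $\mathcal N(0)=0$. If its derivative has a smooth tame family of right inverses near zero, then $\mathcal N$ has a smooth local right inverse that maps zero to zero. The spaces $C^\infty(A)$ and $\mathcal F$ are tame \cite[Part~II, \S1.3]{Hamilton}.

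\begin{proposition}\label{prop:gluing}
The space $\mathcal K$ is finite-dimensional. There are an open neighborhood $\mathcal U$ of zero in $C^\infty(A;\R^M)$ and a smooth map
\[
 \mathcal U\ni h\longmapsto(w(h),v(h),\kappa(h))\in\mathcal F^M\times\mathcal F\times\mathcal K,
\]
vanishing at zero, such that
\begin{equation}\label{eq:glued}
 (L+v)(\Psi^*+\chi h+w)=\eta\kappa\qquad\text{whenever }Lh=0.
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:inverse} gives $\dim\mathcal K<\infty$. Write $\Psi=\Psi^*+\chi h+w$, and consider the smooth tame map
\[
 \mathcal N(h,w,v,\kappa):=\bigl(h,\ [L,\chi]h+Lw+v\Psi-\eta\kappa\bigr)\in C^\infty(A;\R^M)\times\mathcal F^M.
\]
The second component of its derivative is
\[
 ([L,\chi]+v\chi)\dot h+(L+v)\dot w+\dot v\Psi-\eta\dot\kappa .
\]
The first component determines $\dot h$, and Lemma~\ref{lem:inverse} gives a smooth tame right inverse in $(\dot w,\dot v,\dot\kappa)$. Apply the local right inverse of $\mathcal N$ to $(h,0)$. When $Lh=0$, the resulting equation is \eqref{eq:glued}.
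\end{proof}

For $S\in\mathfrak S$, we have $L^\top(S\Psi^*)=SL\Psi^*=0$ and $S\Psi^*\cdot\Psi^*=0$. Thus $\mathcal K_0:=\{S\Psi^*:S\in\mathfrak S\}$ is a subspace of $\mathcal K$. The map $S\mapsto S\Psi^*$ is injective by Lemma~\ref{lem:span}. Let $\mathcal K_1$ be the orthogonal complement of $\mathcal K_0$ in $\mathcal K$, and let $\Pi$ be the projection onto $\mathcal K_1$. The conservation laws will remove the component of $\kappa$ in $\mathcal K_0$. The next lemma supplies parameters for the other component.

\begin{lemma}\label{lem:family}
There is a smooth family of real solutions of $L\Psi_y=0$ on $\Cyl$, defined for small $y\in\mathcal K_1$, such that
\begin{equation}\label{eq:family}
 \Psi_0=\Psi^*,\qquad \Omega_0(\Psi_y)\in\Ran\mathcal T,\qquad \Pi\kappa(\Psi_y-\Psi^*)=y+O(|y|^2).
\end{equation}
\end{lemma}

\begin{proof}
If $L^\top\varphi=0$ and $Lh=0$, the quantity $\mathcal W(\varphi,h):=\int_\T(\varphi\cdot\partial_sh-\partial_s\varphi\cdot h)\,d\theta$ is independent of $s$. By \eqref{eq:ode}, any trigonometric polynomials occur as the Cauchy data on $\{s=5/2\}$ of a solution $h$ on $\Cyl$. Such solutions separate the elements of $\mathcal K$ under $\mathcal W$. We can therefore choose solutions $h_k$, linear in $k\in\mathcal K$, with $\mathcal W(\varphi,h_k)=(\varphi,k)_\eta$ for all $\varphi\in\mathcal K$.

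Differentiate \eqref{eq:glued} at zero in the direction $h_k$, and integrate against $\varphi\in\mathcal K$. The terms containing $\dot w$ and $\dot v$ vanish. Green's formula gives $\int_A\varphi\cdot L(\chi h_k)=\mathcal W(\varphi,h_k)$. Hence $\kappa(h_k)=k+O(|k|^2)$.

Now consider the equations
\[
 \int_{\{s=0\}}S(\Psi^*+h_k)\cdot\partial_s(\Psi^*+h_k)\,d\theta=0,\qquad S\in\mathfrak S.
\]
They hold at $k=0$ by \eqref{eq:Gstar} and Lemma~\ref{lem:flux}(b). Their linearization is $\mathcal W(S\Psi^*,h_k)=(S\Psi^*,k)_\eta$. It maps onto the dual of $\mathfrak S$ and has kernel $\mathcal K_1$. The implicit function theorem gives solutions $k(y)=y+O(|y|^2)$ for small $y\in\mathcal K_1$. Set $\Psi_y=\Psi^*+h_{k(y)}$ and apply Lemma~\ref{lem:flux}(b).
\end{proof}

\section{The attractive Bernoulli--Anderson model}\label{sec:construction}

The solutions $\Psi_y$ need not extend to the origin. We first approximate them on $A$ by solutions that are regular in a disk, using only attractive potentials. We then glue and tune $y$. Throughout this section, fix $R\in(e^4,e^5)$ such that no point of $\spec J$ is a Dirichlet eigenvalue of $-\Delta$ in $B_R$.

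\subsection{Matching the outer solution to the ring}

The oscillators will carry the part of the Gram matrix $G^*$ that is not carried by the field in $B_1$. This part must be positive definite, so we begin by making the interior field small.

\begin{lemma}\label{lem:screen}
Let $\Phi\in C^\infty(\T;\R^M)$ and $\gamma>0$. There is a radial $V_1\in C_c^\infty(B_1)$ with $V_1\le0$ such that the problem
\begin{equation}\label{eq:interior}
 (-\Delta+V_1)\Theta=J\Theta\quad\text{in }B_1,\qquad \Theta=\Phi\quad\text{on }\T
\end{equation}
has a unique solution, and $\|\Theta\|_{L^2(B_1)}<\gamma$.
\end{lemma}

\begin{proof}
Choose $d>0$ so small that $\pi^2/d^2\ge2\|J\|$ and $2\sqrt d\,\|\Phi\|_{L^2(\T)}<\gamma$. We also require that no point of $\spec J$ be a Dirichlet eigenvalue of the disk $\{s<-d\}$. The Dirichlet problem for $-\Delta-J$ is then uniquely solvable in that disk and in the annulus $\{-d<s<0\}$.

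Let $\Theta_0$ vanish in the disk and solve the problem in the annulus, with value zero at $s=-d$ and $\Phi$ at $s=0$. On the cylinder, the harmonic function with these boundary values has norm at most $\sqrt d\,\|\Phi\|$. By Poincar\'e's inequality and the choice of $d$, its difference from $\Theta_0$ satisfies the same bound. Thus $\|\Theta_0\|_{L^2(B_1)}<\gamma$.

Prescribe the value $ae^{\ii n\theta}$ at $s=-d$ and zero at $s=0$, and solve on both sides of $s=-d$. Write the jump of the $s$-derivative as $-N_nae^{\ii n\theta}$. With $J$ replaced by zero, the matrix $N_n$ would be $|n|(1+\coth(|n|d))I$. For large $|n|$, the solutions with and without $J$ both have squared norm $O(|a|^2/|n|)$ on the cylinder. Green's formula therefore gives $N_n-2|n|I\to0$.

Add the potential $-(2k+1)\delta(s+d)$ on the cylinder, where $k$ is a large integer. The trace $\tau$ of a solution at $s=-d$ must satisfy
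\[
 \bigl(N_n-(2k+1)I\bigr)\widehat\tau_n=\partial_s\widehat{(\Theta_0)}_n(-d+0).
\]
Since $\bigl|2|n|-2k-1\bigr|\ge1$, the matrices on the left have inverses of norm at most two for all $n$ when $k$ is large. For fixed $n$, these inverses tend to zero as $k\to\infty$. The problem is thus uniquely solvable, and $\tau\to0$ in every Sobolev norm. Its solution tends to $\Theta_0$. Fix $k$ for which this solution has norm less than $\gamma$.

Finally, replace $\delta(s+d)$ by a smooth nonnegative approximate identity. The corresponding forms converge in norm on $H^1(B_1)$, because $\|f(s,\cdot)-f(s',\cdot)\|_{L^2(\T)}\le|s-s'|^{1/2}\|\nabla f\|$. Unique solvability and the strict bound persist.
\end{proof}

Apply the lemma with $\Phi=\Psi^*|_\T$ and with $\gamma^2$ equal to the least eigenvalue of $G^*$. Put
\[
 V_0:=V_1+|x|^{-2}q(\log|x|).
\]
This potential is smooth, radial and nonpositive, and it vanishes near $\T$. Let $\delta_\T$ denote arc length on $\T$. Given $g\in C^\infty(\T;\R^n)$ and a real symmetric matrix $D$ of order $n$, the \emph{limiting system} for $(U,Y)\in H^1(B_R;\R^M)\times\R^{M\times n}$ is
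\begin{equation}\label{eq:system}
 (-\Delta+V_0)U+Yg\,\delta_\T=JU,\qquad \int_\T Ug^\top d\theta+YD=JY.
\end{equation}
Its left-hand side acts row by row through the symmetric form
\[
 \mathfrak a(\psi,c):=\int_{B_R}(|\nabla\psi|^2+V_0\psi^2)\,dx+2\int_\T\psi\,(c\cdot g)\,d\theta+c\cdot Dc .
\]
On $H_0^1(B_R)\oplus\R^n$, this form defines a self-adjoint operator in $L^2(B_R)\oplus\R^n$ with compact resolvent. We call $(g,D)$ \emph{nonresonant} if this operator has no eigenvalue in $\spec J$. In that case, a solution of \eqref{eq:system} is determined by the values of $U$ on $\partial B_R$.

\begin{lemma}\label{lem:match}
There are an even integer $\ell$ and, for small $y$, nonresonant data $(g_y,D_y)$ with $n=2\ell$ for which \eqref{eq:system} has a solution $(U_y,Y_y)$ satisfying $U_y=\Psi_y$ on $1\le|x|\le R$. The data depend continuously on $y$, with $g_y$ continuous in $C^\infty(\T)$.
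\end{lemma}

\begin{proof}
\textit{Step 1: exact matching with $M$ oscillators.} Put $\Phi=\Psi_y|_\T$, let $\Theta_y$ solve \eqref{eq:interior}, and set $\Sigma=(\partial_s\Psi_y-\partial_s\Theta_y)|_\T$. Define $U_y=\Theta_y$ in $B_1$ and $U_y=\Psi_y$ outside. By \eqref{eq:Gstar} and \eqref{eq:family}, we can write $\Omega_0(\Psi_y)=\mathcal T(G_y)$ with $G_y$ continuous and $G_0=G^*$. For small $y$, the matrix $G:=G_y-\int_{B_1}\Theta_y\Theta_y^\top dx$ is positive definite. By Lemma~\ref{lem:flux}(a),
\begin{equation}\label{eq:sym}
 \int_\T(\Phi\Sigma^\top-\Sigma\Phi^\top)\,d\theta=JG-GJ^\top.
\end{equation}
Set
\[
 Y:=G^{1/2},\qquad g:=Y^{-1}\Sigma,\qquad D:=Y^{-1}\Bigl(JG-\int_\T\Phi\Sigma^\top d\theta\Bigr)Y^{-1}.
\]
The matrix $D$ is symmetric by \eqref{eq:sym}. The first equation in \eqref{eq:system} reduces to $Yg=\Sigma$, and the second follows by substitution. Thus $(U_y,Y)$ solves \eqref{eq:system}.

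\textit{Step 2: the possible resonances.} Take $y=0$, and define $\tau(\psi,c):=\psi|_\T-\Phi\cdot Y^{-1}c$. We claim that $\tau$ is injective on the eigenspace of $\mathfrak a$ at each $E\in\spec J$.

Let $(\psi,c)$ belong to this eigenspace and satisfy $\tau(\psi,c)=0$. Put $e=Y^{-1}c$. Using $D=Y^{-1}(GJ^\top-\int_\T\Sigma\Phi^\top d\theta)Y^{-1}$, we obtain
\[
 EYe=\int_\T g\psi\,d\theta+Dc=YJ^\top e.
\]
Hence $J^\top e=Ee$. It follows from \eqref{eq:system} that $\psi-e\cdot U_0$ solves $(-\Delta+V_0-E)f=0$ in $B_R$. This function vanishes on $\T$, and hence in $B_1$ by uniqueness for \eqref{eq:interior}. Since $V_0$ is radial, separation of variables shows that it vanishes in $B_R$. Therefore $e\cdot\pp=0$ on $\partial B_R$. But $-\Delta(e\cdot\pp)=E(e\cdot\pp)$, so the choice of $R$ gives $e=0$. Thus $c=0$ and $\psi=0$, which proves the claim.

\textit{Step 3: removal of the resonances.} Let $\beta(\theta)$ be the column formed by the first $n'$ elements of the real trigonometric basis. For large $n'$, the map $\tau_\beta:=\int_\T\beta\,\tau\,d\theta$ is still injective on each of these finite-dimensional eigenspaces. Choose $n'$ so that $M+n'=2\ell$ with $\ell$ even. For $\epsilon>0$ and small $y$, set
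\[
 g_y:=\begin{pmatrix}g\\ \epsilon\beta\end{pmatrix},\qquad
 D_y:=\begin{pmatrix}D&\Gamma\\ \Gamma^\top&0\end{pmatrix},\qquad
 Y_y:=\begin{pmatrix}Y&0\end{pmatrix},\qquad
 \Gamma:=-\epsilon Y^{-1}\int_\T\Phi\beta^\top d\theta.
\]
Then $(U_y,Y_y)$ solves the enlarged system. At $y=0$, the enlarged form is $\mathfrak a(\psi,c)+2\epsilon\,c'\cdot\tau_\beta(\psi,c)$, where $c'\in\R^{n'}$. Write $\mathbf x=(\psi,c)$. An eigenvector at $E\in\spec J$ satisfies $Ec'=\epsilon\tau_\beta(\mathbf x)$. Since $E>0$, we have $\mathbf x\ne0$ and, for all $\mathbf x'$ in the form domain,
\begin{equation}\label{eq:perturbed}
 \mathfrak a(\mathbf x;\mathbf x')-E\langle\mathbf x,\mathbf x'\rangle+\epsilon^2E^{-1}\tau_\beta(\mathbf x)\cdot\tau_\beta(\mathbf x')=0.
\end{equation}
Suppose that normalized solutions $\mathbf x_\epsilon$ exist along a sequence $\epsilon\to0$. They are bounded in the form domain. A subsequence converges, weakly there and strongly in $L^2$, to a normalized eigenvector $\mathbf x_0$ of $\mathfrak a$ at $E$. Taking $\mathbf x'=\mathbf x_0$ in \eqref{eq:perturbed} gives $\tau_\beta(\mathbf x_\epsilon)\cdot\tau_\beta(\mathbf x_0)=0$. Hence $\tau_\beta(\mathbf x_0)=0$, a contradiction. We can therefore fix $\epsilon>0$ so that $(g_0,D_0)$ is nonresonant. Continuity of the forms gives nonresonance for small $y$.
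\end{proof}

Fix $\zeta\in C_c^\infty((-1,1);[0,1])$ equal to one near zero. With the ring potential \eqref{eq:ring}, define
\begin{equation}\label{eq:Vym}
 V_{y,m}:=V_0+|x|^{-2}\zeta(s)\,Q_m^{g_y,D_y}(s,\theta).
\end{equation}
For large $m$, this potential is nonpositive. It is smooth, is supported in $B_{e^4}$, and equals $|x|^{-2}q$ for $s\ge1$.

\begin{proposition}\label{prop:approx}
Let $\delta>0$ be small. For all large $m$ and all $|y|\le\delta$, the problem
\[
 (-\Delta+V_{y,m})\Psi_{y,m}=J\Psi_{y,m}\quad\text{in }B_R,\qquad \Psi_{y,m}=\Psi_y\quad\text{on }\partial B_R
\]
has a unique solution. It depends continuously on $y$, and $\Psi_{y,m}\to\Psi_y$ in $C^\infty(A)$, uniformly for $|y|\le\delta$.
\end{proposition}

\begin{proof}
Consider a sequence $m\to\infty$ with $y_m\to y$ and real numbers $\lambda_m\to\lambda$. Suppose that $U^m$ solves the equation with potential $V_{y_m,m}$ and boundary value $\lambda_m\Psi_{y_m}$, and that $U^m$ is bounded in $L^2(B_R)$. Away from $\T$, the potentials converge uniformly to $V_0$. Elliptic estimates bound $U^m$ in $H^2$ there, up to $\partial B_R$.

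Choose a cutoff $\zeta_1(s)$ equal to one near zero and supported where $\zeta=1$ and $V_0=0$. Apply Proposition~\ref{prop:ring} to the components of $\zeta_1U^m$. The right-hand side is $\zeta_1e^{2s}JU^m-[\Delta_\Cyl,\zeta_1]U^m$, which is bounded in $L^2$. Along a subsequence, we obtain $U\in H^1(B_R;\R^M)$ and a matrix $Y$ such that
\[
 U^m-Yz_m\longrightarrow U\quad\text{in }L^2(B_R),\qquad \|U^m\|^2\longrightarrow\|U\|^2+\operatorname{tr}(YY^\top).
\]
Since $z_m$ concentrates on $\{s=0\}$, the integral of the right-hand side against $z_m^\top$ tends to $JY$. By \eqref{eq:ringlimit}, the pair $(U,Y)$ solves \eqref{eq:system} with data $(g_y,D_y)$ and boundary value $\lambda\Psi_y$. Nonresonance gives $(U,Y)=\lambda(U_y,Y_y)$.

In particular, there is no such sequence with $\lambda=0$ and $\|U^m\|=1$. This proves uniqueness for large $m$, and existence follows from the Fredholm alternative. It also gives a uniform bound for $\|\Psi_{y,m}\|$, since an unbounded sequence could be normalized. Taking $\lambda_m=1$ now gives convergence in $L^2$ near $A$, uniformly in $y$. Near $A$, all these functions solve $L\Psi=0$, so the convergence holds in $C^\infty(A)$. For fixed $m$, continuity in $y$ follows from unique solvability and the continuity of the data.
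\end{proof}

\subsection{Exact tuning and the transparent impurity}

\begin{theorem}\label{thm:transparent}
For every finite nonempty set $\Xi\subset\R^2\setminus\{0\}$, every $N\ge1$ and every $\rho>0$, there is a nonzero potential $V\in C_c^\infty(B_\rho)$ with $V\le0$ that is transparent of order $N$ at $\Xi$.
\end{theorem}

\begin{proof}
Since $\Xi$ is arbitrary, scaling reduces the assertion to $\rho=e^5$.

\textit{Step 1: choice of neighborhoods.} The injectivity of $S\mapsto S\Psi^*$ gives $\int_A\eta|S\Psi^*|^2\ge c\|S\|^2$ on $\mathfrak S$. We may therefore shrink $\mathcal U$ in Proposition~\ref{prop:gluing} so that, for all $h\in\mathcal U$ and all nonzero $S\in\mathfrak S$,
\begin{equation}\label{eq:small}
 \|v(h)\|_\infty<\nu^2,\qquad \int_A\eta\,S\bigl(\Psi^*+\chi h+w(h)\bigr)\cdot S\Psi^*>0.
\end{equation}
Choose $\delta>0$ so that Proposition~\ref{prop:approx} applies and, for $|y|\le\delta$,
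\[
 \Psi_y-\Psi^*\in\mathcal U,\qquad |y-\Pi\kappa(\Psi_y-\Psi^*)|\le\delta/2.
\]
This is possible by \eqref{eq:family}.

\textit{Step 2: tuning.} Put $h_{y,m}=(\Psi_{y,m}-\Psi^*)|_A$, so that $Lh_{y,m}=0$. The set $\{\Psi_y-\Psi^*:|y|\le\delta\}$ is compact in $\mathcal U$. By Proposition~\ref{prop:approx} and the continuity of $\kappa$, we can fix $m$ so large that $h_{y,m}\in\mathcal U$ and
\[
 y\longmapsto y-\Pi\kappa(h_{y,m})
\]
maps the closed ball $\{|y|\le\delta\}$ continuously into itself. Brouwer's theorem gives $y$ with $\Pi\kappa(h_{y,m})=0$. For $h=h_{y,m}$, we thus have $\kappa(h)=S\Psi^*$ with $S\in\mathfrak S$.

\textit{Step 3: conclusion.} Define
\[
 V:=V_{y,m}+|x|^{-2}v(h),\qquad
 \Psi:=\begin{cases}
 \Psi_{y,m},&|x|\le e^2,\\
 \Psi^*+\chi h+w(h),&e^2\le|x|\le e^3,\\
 \Psi^*,&|x|\ge e^3.
 \end{cases}
\]
Both functions are smooth on $\R^2$. For $|x|\ge e^4$, we have $V=0$ and $\Psi=\pp$. On $A$, the potential is $|x|^{-2}(v-\nu^2)<0$, and elsewhere it equals $V_{y,m}\le0$. By \eqref{eq:glued},
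\[
 (-\Delta+V-J)\Psi=|x|^{-2}\eta\,S\Psi^*.
\]
Lemma~\ref{lem:flux}(c) gives $\int_A\eta\,S\Psi\cdot S\Psi^*\,ds\,d\theta=0$. By \eqref{eq:small}, this forces $S=0$. Hence \eqref{eq:transparent} holds.
\end{proof}

\subsection{Delocalization at the prescribed energies}

We now combine the construction with the transport estimate.

\begin{theorem}\label{thm:main}
Let $0<\varepsilon<1$, and let $\Xi\subset\R^2\setminus\{0\}$ be finite and nonempty. There are $u\in C_c^\infty(B_{1/4})$, with $u\ge0$ and $u(0)>0$, and $\phi\in C_c^\infty(\R^2)$ such that the operators \eqref{eq:model} have the following properties for every $\xi\in\Xi$.
\begin{itemize}
\item[(a)] For every $\omega\in\{0,1\}^{\Z^2}$, the equation $H_\omega\psi=|\xi|^2\psi$ has a bounded solution equal to $e^{\ii\xi\cdot x}$ outside $\Z^2+B_{1/4}$.
\item[(b)] Let $F$ be a bounded Borel function equal to one near $|\xi|^2$, and put $\phi_{\omega,t}=e^{-\ii tH_\omega}F(H_\omega)\phi$. There are $c,t_0>0$ such that, for every $\omega\in\{0,1\}^{\Z^2}$, $t\ge t_0$ and $p>0$,
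\begin{equation}\label{eq:main}
 \int_{|x-2t\xi|\le t^{1-\varepsilon/2}}|\phi_{\omega,t}|^2\,dx\ge c\,t^{-\varepsilon},\qquad
 \int_{\R^2}|x|^p|\phi_{\omega,t}|^2\,dx\ge c\,|\xi|^p\,t^{p-\varepsilon}.
\end{equation}
\end{itemize}
In particular, $H_\omega$ is not dynamically localized in any neighborhood of $|\xi|^2$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:transparent} with $\rho=1/8$ and $N\ge2+4/\varepsilon$. Choose $x_0$ with $V(x_0)<0$, and set $u=-V(\cdot+x_0)$. Then $-u$ is transparent of order $N$ at $\Xi$ in $B_{1/4}$. Assumption~\ref{ass:transparent} holds with $X=\{j:\omega_j=1\}$, and Theorem~\ref{thm:transport} gives (a).

Let $\phi\ge0$ be a nonzero smooth function supported in a disk of radius less than $1/5$ about $(1/2,1/2)$. If the radius is small, then $\int e^{-\ii\xi\cdot x}\phi\,dx\ne0$ for all $\xi\in\Xi$. By \eqref{eq:psik}, the function $\psi_\xi^X$ equals $e^{\ii\xi\cdot x}$ on the support of $\phi$. Thus $|\langle\psi_\xi^X,\phi\rangle|$ is positive and independent of $\omega$. The first bound in \eqref{eq:main} follows from \eqref{eq:transport}. For large $t$, we have $|x|\ge|\xi|t$ on its domain of integration, which gives the second bound.
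\end{proof}

\begin{corollary}\label{cor:transition}
For the function $u$ in Theorem~\ref{thm:main} and any nondegenerate Bernoulli law, the operator $H_\omega$ is dynamically localized in an interval at the bottom of its spectrum and is delocalized at each energy $|\xi|^2$, $\xi\in\Xi$.
\end{corollary}

\begin{proof}
Germinet and Klein consider $-\Delta+\sum_j\omega_j'u(\cdot-j)$, where $u\ge0$ is bounded, compactly supported and bounded away from zero near the origin, and the $\omega_j'$ are independent with a common nondegenerate law of bounded support. They prove that there is an interval $[E_{\inf},E_0)$ at the bottom of the almost sure spectrum in which the spectrum is pure point, with dynamical localization on compact subintervals \cite[Corollary~1.4]{GK}. Take $\omega_j'=-\omega_j$ and combine this with Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:displacement}
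With the same $u$ and $\phi$, the bounds \eqref{eq:main} hold for $-\Delta-\sum_{j\in\Z^2}u(x-j-d_j)$, uniformly over all displacements with $|d_j|\le1/4$. In particular, they hold for independent displacements with an absolutely continuous law in this disk.
\end{corollary}

\begin{proof}
The disks $j+d_j+B_{1/4}$ lie in $j+B_{1/2}$. They are disjoint and do not meet the support of $\phi$. The proof of Theorem~\ref{thm:main} applies with $X=\{j+d_j:j\in\Z^2\}$.
\end{proof}

\begin{remark}
Replacing $\omega_j$ by $1-\omega_j$ rewrites \eqref{eq:model} as $-\Delta+V_{\rm per}+\sum_j\omega_ju(x-j)$, where $V_{\rm per}=-\sum_ju(\cdot-j)$. Theorem~\ref{thm:main} therefore also gives an example with repulsive Bernoulli impurities in a smooth periodic background.
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

Critical energies of Bernoulli--Anderson models occur in the plane as well as on the line. They can be placed at any finite set of positive energies, and the resulting transport can be arbitrarily close to ballistic. Consequently, dynamical localization at all energies cannot hold for the whole class of two-dimensional Anderson Hamiltonians. A general theorem must restrict the single-site law, restrict the single-site potential, or exclude some energies.

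For an alloy-type model, the mechanism requires a discrete law of the couplings. Indeed, the forward scattering amplitude of $\lambda u$ at a fixed wave vector is real analytic in $\lambda$, and its derivative at zero is a nonzero multiple of $\int u\,dx$. The transparent couplings are therefore isolated. Our result is compatible with pure point spectrum, as are the one-dimensional examples in \cite{JSS,DLS}.

Several questions remain. We have not determined the spectral type of $H_\omega$ near the prescribed energies. The ring uses a deep attractive well, so it gives no repulsive example with zero background. It also uses the fact that each nonzero angular eigenvalue on the circle has multiplicity two. An extension to higher dimensions would need another way to isolate finitely many modes in a thin shell.

\appendix
\section{A tame right inverse for the linearized gluing problem}\label{app:inverse}

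We prove the linear result used in Proposition~\ref{prop:gluing}. The adjoint system is of finite type, and we reduce the problem to an iterated divergence equation. This is a standard route to support-preserving solution operators; see \cite{IMOT} for a general theory. Here we also need tame dependence on the coefficients.

Let $H_A^k$ be the space of functions in $H^k(\Cyl)$ supported in $A$, with norm $\|\cdot\|_k$. Thus $\mathcal F=\bigcap_kH_A^k$. We say that an operator \emph{gains $j$ derivatives} if it maps $H_A^k$ boundedly into $H_A^{k+j}$ for every $k\ge0$. For $\mathfrak p=(\Psi,v)\in C^\infty(A;\R^M)\times\mathcal F$, set
\[
 \mathcal L_{\mathfrak p}(\dot w,\dot v):=(L+v)\dot w+\dot v\Psi,\qquad
 \mathcal L_{\mathfrak p}^\top\varphi:=\bigl((L^\top+v)\varphi,\ \varphi\cdot\Psi\bigr),\qquad \mathfrak p_*:=(\Psi^*,0).
\]

\begin{lemma}\label{lem:inverse}
The space $\mathcal K$ is finite-dimensional. For $\mathfrak p$ near $\mathfrak p_*$, the operators
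\[
 \widehat{\mathcal L}_{\mathfrak p}:\mathcal F^M\times\mathcal F\times\mathcal K\to\mathcal F^M,\qquad
 \widehat{\mathcal L}_{\mathfrak p}(\dot w,\dot v,\dot\kappa):=\mathcal L_{\mathfrak p}(\dot w,\dot v)-\eta\dot\kappa,
\]
have a smooth tame family of right inverses.
\end{lemma}

\begin{proof}
\textit{Step 1: prolongation of the adjoint.} By Lemma~\ref{lem:span} and compactness, there is an integer $n$ such that $\bar\partial^b\Psi$, $0\le b<n$, span $\C^M$ at every point of $A$, for all $\Psi$ near $\Psi^*$. Since $\Psi$ is real, the same holds with $\partial$ in place of $\bar\partial$.

Consider linear differential expressions in an arbitrary smooth $\varphi$. Write $\equiv$ for equality modulo derivatives of $\mathcal L_{\mathfrak p}^\top\varphi$ and derivatives of $\varphi$ of order less than $n$. All coefficients will be smooth functions of $s$ and of finitely many derivatives of $\mathfrak p$. We have
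\[
 \partial\bar\partial\varphi=(q+v-e^{2s}J^\top)\varphi-(L^\top+v)\varphi.
\]
Repeated use of this identity reduces $\partial^a\bar\partial^b\varphi$, for $a,b\ge1$, to the pure derivatives $\partial^{a'}\varphi$ and $\bar\partial^{b'}\varphi$ with $a'<a$ and $b'<b$. Hence $\partial^a\bar\partial^b\varphi\equiv0$ for $1\le a,b\le n$. Leibniz's rule now gives
\[
 0\equiv\partial^n\bar\partial^b(\varphi\cdot\Psi)\equiv\partial^n\varphi\cdot\bar\partial^b\Psi,\qquad 0\le b<n.
\]
The matrix $\Lambda$ with rows $(\bar\partial^b\Psi)^\top$ is injective. Applying its left inverse $(\Lambda^*\Lambda)^{-1}\Lambda^*$ gives $\partial^n\varphi\equiv0$. Similarly, $\bar\partial^n\varphi\equiv0$. Thus every derivative of order $n$ is equivalent to zero. Taking real parts of the coefficients, we obtain real differential operators $\mathcal D_a$ and $\mathcal B_a$, with $\mathcal B_a$ of order less than $n$, such that $\mathcal D_a\mathcal L_{\mathfrak p}^\top=\partial_s^a\partial_\theta^{n-a}+\mathcal B_a$. Transposition gives, on $\mathcal F^M$,
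\begin{equation}\label{eq:prolong}
 \mathcal L_{\mathfrak p}\mathcal D_a^\top=(-1)^n\partial_s^a\partial_\theta^{n-a}+\mathcal B_a^\top,\qquad 0\le a\le n.
\end{equation}

\textit{Step 2: a parametrix.} Let $\mathcal G_\pm=(1+|D_\theta|\pm\partial_s)^{-1}$, where $D_\theta=-\ii\partial_\theta$. These Fourier multipliers map $H^k(\Cyl)$ into $H^{k+1}(\Cyl)$. The operator $\mathcal G_+$ preserves support in $\{s\ge2\}$, and $\mathcal G_-$ preserves support in $\{s\le3\}$. Let $\mathsf H$ be the bounded multiplier in $\theta$ with $\partial_\theta\mathsf H=|D_\theta|$ that annihilates constants. Then
\[
 T_1:=\chi\mathcal G_+-(1-\chi)\mathcal G_-,\qquad T_2:=\mathsf H\bigl(\chi\mathcal G_++(1-\chi)\mathcal G_-\bigr)
\]
preserve support in $A$ and gain one derivative. Moreover,
\[
 \partial_sT_1+\partial_\theta T_2-I=\chi'(\mathcal G_++\mathcal G_-)-\chi\mathcal G_+-(1-\chi)\mathcal G_-
\]
also gains one derivative. Iterating $n$ times gives operators $\mathcal S_a$ that gain $n$ derivatives and for which $\sum_a(-1)^n\partial_s^a\partial_\theta^{n-a}\mathcal S_a-I$ gains one. Put $\mathcal S_{\mathfrak p}=\sum_a\mathcal D_a^\top\mathcal S_a$. By \eqref{eq:prolong},
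\begin{equation}\label{eq:parametrix}
 \mathcal L_{\mathfrak p}\mathcal S_{\mathfrak p}=I+K_{\mathfrak p},
\end{equation}
where $K_{\mathfrak p}$ gains one derivative and depends continuously on $\mathfrak p$ in each operator norm.

\textit{Step 3: the cokernel.} The operator $I+K_{\mathfrak p_*}$ is Fredholm of index zero on $L^2(A;\R^M)$. If $(I+K_{\mathfrak p_*})f\in\mathcal F^M$, then $f\in\mathcal F^M$. By \eqref{eq:parametrix}, the range of $\mathcal L_{\mathfrak p_*}$ therefore contains all elements of $\mathcal F^M$ orthogonal to a finite-dimensional subspace of $L^2$. Consequently, its annihilator in $L^2$ is finite-dimensional, and the range consists exactly of the elements of $\mathcal F^M$ orthogonal to this annihilator. The annihilator is $\mathcal K$. Since $(\cdot,\cdot)_\eta$ is positive definite, $\widehat{\mathcal L}_{\mathfrak p_*}$ is onto.

The space $\mathcal F^M$ is dense in $L^2$. Hence $I+K_{\mathfrak p_*}$ becomes invertible after adding a finite-rank operator with range in $\mathcal F^M$. By surjectivity, we can write that operator as $\widehat{\mathcal L}_{\mathfrak p_*}\mathcal E$, where $\mathcal E:L^2\to\mathcal F^M\times\mathcal F\times\mathcal K$ has finite rank. Then
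\[
 \widehat{\mathcal L}_{\mathfrak p}(\mathcal S_{\mathfrak p}+\mathcal E)=I+\widehat K_{\mathfrak p},\qquad
 \widehat K_{\mathfrak p}:=K_{\mathfrak p}+\widehat{\mathcal L}_{\mathfrak p}\mathcal E,
\]
and $I+\widehat K_{\mathfrak p}$ has a uniformly bounded inverse on $L^2$ for $\mathfrak p$ near $\mathfrak p_*$.

\textit{Step 4: tame estimates.} The standard tame estimates for products and compositions give a fixed integer $k_0$ such that, for $k\ge1$ and $\mathfrak p$ near $\mathfrak p_*$,
\[
 \|\widehat K_{\mathfrak p}f\|_k\le C_k\bigl(\|f\|_{k-1}+(1+\|\mathfrak p\|_{C^{k+k_0}})\|f\|_0\bigr).
\]
Induction on $k$ yields
\[
 \|(I+\widehat K_{\mathfrak p})^{-1}f\|_k\le C_k\bigl(\|f\|_k+(1+\|\mathfrak p\|_{C^{k+k_0}})\|f\|_0\bigr).
\]
The resolvent identity shows that these inverses are jointly continuous in $(\mathfrak p,f)$. They thus form a tame family on $\mathcal F^M$. A tame family of inverses of a smooth tame family of linear maps is smooth tame \cite[Part~II, Theorem~3.1.1]{Hamilton}. Therefore $(\mathcal S_{\mathfrak p}+\mathcal E)(I+\widehat K_{\mathfrak p})^{-1}$ is the required family of right inverses.
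\end{proof}

\begin{thebibliography}{99}

\bibitem{AALR} E.~Abrahams, P.~W. Anderson, D.~C. Licciardello, and T.~V. Ramakrishnan. Scaling theory of localization: absence of quantum diffusion in two dimensions. \emph{Phys. Rev. Lett.}, 42:673--676, 1979.

\bibitem{BCN} A.-S. Bonnet-Ben~Dhia, L.~Chesnel, and S.~A. Nazarov. Non-scattering wavenumbers and far field invisibility for a finite set of incident/scattering directions. \emph{Inverse Problems}, 31:045006, 2015.

\bibitem{BK} J.~Bourgain and C.~E. Kenig. On localization in the continuous Anderson--Bernoulli model in higher dimension. \emph{Invent. Math.}, 161:389--426, 2005.

\bibitem{CGV} P.~Capuzzi, M.~Gattobigio, and P.~Vignolo. Enhancing quantum coherence with short-range correlated disorder. arXiv:1510.01883, 2015.

\bibitem{CdV} Y.~Colin~de Verdi\`ere. Sur une hypoth\`ese de transversalit\'e d'Arnold. \emph{Comment. Math. Helv.}, 63:184--193, 1988.

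\bibitem{Corvino} J.~Corvino. Scalar curvature deformation and a gluing construction for the Einstein constraint equations. \emph{Comm. Math. Phys.}, 214:137--189, 2000.

\bibitem{DLS} D.~Damanik, D.~Lenz, and G.~Stolz. Lower transport bounds for one-dimensional continuum Schr\"odinger operators. \emph{Math. Ann.}, 336:361--389, 2006.

\bibitem{DSS} D.~Damanik, R.~Sims, and G.~Stolz. Localization for one-dimensional, continuum, Bernoulli--Anderson models. \emph{Duke Math. J.}, 114:59--100, 2002.

\bibitem{DWP} D.~H. Dunlap, H.-L. Wu, and P.~W. Phillips. Absence of localization in a random-dimer model. \emph{Phys. Rev. Lett.}, 65:88--91, 1990.

\bibitem{ES} A.~Elgart and S.~Sodin. The trimmed Anderson model at strong disorder: localisation and its breakup. \emph{J. Spectr. Theory}, 7:87--110, 2017.

\bibitem{GK} F.~Germinet and A.~Klein. A comprehensive proof of localization for continuous Anderson models with singular random potentials. \emph{J. Eur. Math. Soc.}, 15:53--143, 2013.

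\bibitem{GKS} F.~Germinet, A.~Klein, and J.~H. Schenker. Dynamical delocalization in random Landau Hamiltonians. \emph{Ann. of Math.}, 166:215--244, 2007.

\bibitem{GN} P.~G. Grinevich and R.~G. Novikov. Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials. \emph{Comm. Math. Phys.}, 174:409--446, 1995.

\bibitem{Hamilton} R.~S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc. (N.S.)}, 7:65--222, 1982.

\bibitem{Hilke} M.~Hilke. Non-interacting electrons and the metal-insulator transition in 2D with correlated impurities. arXiv:cond-mat/0306227, 2003.

\bibitem{HKK1} P.~D. Hislop, W.~Kirsch, and M.~Krishna. Eigenfunctions and quantum transport with applications to trimmed Schr\"odinger operators. arXiv:2401.07262, 2024.

\bibitem{HKK2} P.~D. Hislop, W.~Kirsch, and M.~Krishna. Dynamical localization and delocalization for random Schr\"odinger operators with $\delta$-interactions in $\R^3$. arXiv:2509.00824, 2025.

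\bibitem{HV} N.~Hovsepyan and M.~S. Vogelius. Scattering of plane waves. arXiv:2509.19716, 2025.

\bibitem{IMOT} P.~Isett, Y.~Mao, S.-J. Oh, and Z.~Tao. Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I: General theory. arXiv:2509.04617, 2025.

\bibitem{JSS} S.~Jitomirskaya, H.~Schulz-Baldes, and G.~Stolz. Delocalization in random polymer models. \emph{Comm. Math. Phys.}, 233:27--48, 2003.

\bibitem{KHP} C.~G. King, S.~A.~R. Horsley, and T.~G. Philbin. Designing scattering-free isotropic index profiles using phase-amplitude equations. arXiv:1802.02236, 2018.

\bibitem{OAI3} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{OAI2} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, \texttt{github.com/openai/math}, 2026.

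\bibitem{PRR} G.~Panati, C.~Rojas-Molina, and V.~Rossi. Dynamical delocalization in disordered 2D Chern insulators. arXiv:2604.27194, 2026.

\bibitem{RS} C.~Radin and B.~Simon. Invariant domains for the time-dependent Schr\"odinger equation. \emph{J. Differential Equations}, 29:289--296, 1978.

\end{thebibliography}

\end{document}
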